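# Determinizing Two-Way Automata on Exponentially Long Inputs, and Directed Reachability in Space Linear in the Treewidth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every $n$-state two-way nondeterministic finite automaton can be simulated, on inputs of length at most $\ell$, by a two-way deterministic automaton with $2^{O(n)}\ell^{O(1)}$ states. Hence $2^{O(n)}$ states suffice on exponentially long inputs, and on all inputs when the language is finite or cofinite. This follows from a general algorithm. Given a directed graph and a tree decomposition of width $w$, of total size $N$, reachability can be decided deterministically in polynomial time with $O(w+\log N)$ bits of memory. In particular, directed reachability is in logarithmic space for decompositions of logarithmic width.

## 1 Introduction

How much memory does it take to remove nondeterminism from a machine that may reread its input? For finite automata this is the problem of Sakoda and Sipser [SS78], which asks for the cost of converting two-way nondeterministic automata (2NFAs) into two-way deterministic ones (2DFAs). A recent preprint proves that $2^{\Omega(n)}$ states are needed, even for a one-way source [Ope26]. For one-way sources, the subset construction matches this order of growth.

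For two-way sources, a set of states does not summarize a prefix of the input, because a computation may return to the prefix many times. Shepherdson's construction [She59] records a binary relation on states instead, and so uses $2^{O(n^2)}$ states. Guillon, Prigioniero, and Taheri [GPT26] avoid this cost for complementation by writing these relations on the tape of a 1-limited automaton. A 2DFA cannot write. It can recompute the relations entry by entry, in the manner of Savitch [Sav70], but it then stores the name of a state at each level of the recursion. On inputs of length $\ell\ge n$ this gives $\ell^{O(\log n)}$ states, as follows from the work of Monien and Sudborough [MS82].

The same difficulty arises for every directed graph with a tree decomposition of width $w$. Reachability is in logarithmic space when $w$ is constant [EJT10]. For general $w$, Jain and Tewari [JT19] obtained polynomial time with space $O(w\log N)$. Savitch's method uses space $O(\log w\log N)$, which is superlogarithmic as soon as $w$ is unbounded. Applying the tree evaluation algorithm of Cook and Mertz [CM24] to reachability relations requires registers of $w^2$ bits. None of these methods gives logarithmic space at width $\log N$.

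| Problem | Earlier bound | This paper |
|---|---|---|
| 2NFA to 2DFA, inputs of length $2^{O(n)}$ | $2^{O(n\log n)}$, via [MS82] | $2^{O(n)}$ |
| Space for width $w$, in polynomial time | $O(w\log N)$ [JT19] | $O(w+\log N)$ |
| Space for bandwidth $O(\log N)$ | $O(\log N\log\log N)$ [MS82] | $O(\log N)$ |

*Table 1. Costs of removing nondeterminism. The first row counts states and the others count bits.*

**Our results.** We show that a constant number of bits per vertex of one bag, and a constant number of bits per level of the recursion, are enough. Reachability can be decided in polynomial time and space $O(w+\log N)$ (Theorem 5.2). Consequently, $2^{O(n)}\ell^{O(1)}$ states suffice to determinize a 2NFA on inputs of length at most $\ell$, over any alphabet (Theorem 5.4). Finite and cofinite languages cost $2^{O(n)}$ states with no restriction on the length (Corollary 5.5). On inputs of length $2^{o(n)}$ the cost is $2^{o(n)}$, so every exponential lower bound must use exponentially long words. We do not determine the cost for arbitrary languages on inputs of unrestricted length.

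**Method and related work.** We replace Boolean matrices by matrices over the field with 16 elements. These are never stored, but only applied to three vectors shared by all levels of the recursion. This use of registers is due to Ben-Or and Cleve [BC92] and underlies catalytic computation [BCKLS14]. The closest algorithms are the catalytic reachability algorithms of [CP26, Ede26, CDKMR26], in particular Edenhofer's catalytic version of Savitch's algorithm. They count walks modulo numbers that grow with the graph.

Over a field of constant size, a constant fraction of the nonzero entries may cancel at every multiplication. The main point of our construction is that this loss can be repaired at each level with a constant number of recursive calls, and deterministically. We use random linear forms in place of disjunctions, as in [Raz87], generated as in [AGHP92]. We walk on an expander in place, as in [Rei08]. Hash functions are first chosen one at a time, as in [Nis94], and are later reused after a rounding step, following Saks and Zhou [SZ99].

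**Outline.** Section 2 fixes the notation. Section 3 evaluates circuits of Boolean matrices with an additive space overhead of $O(\log^2N)$. Section 4 reduces this overhead to $O(\log N)$. Section 5 derives the results on graphs and automata, and Section 6 concludes.

## 2 Preliminaries

We write $[n]=\{0,\dots,n-1\}$, and logarithms are in base 2. The *density* of a subset $Z$ of a finite set $\Omega$ is $|Z|/|\Omega|$. Algorithms are deterministic Turing machines with a read-only input, and space is counted in bits.

**Definition 2.1.** A *2NFA* consists of a finite set $Q$ of states, an alphabet $\Sigma$, states $q_0,q_f\in Q$, and a function
$$\delta:Q\times(\Sigma\cup\{\vdash,\dashv\})\to 2^{Q\times\{-1,+1\}}.$$
On input $v$, the cells $0,\dots,|v|+1$ contain ${\vdash}v{\dashv}$. The *configuration graph* has vertex set $Q\times[|v|+2]$, and an edge for each move allowed by $\delta$ that stays on the tape. The word is accepted if $(q_f,|v|+1)$ is reachable from $(q_0,1)$. The automaton is a *2DFA* if every value of $\delta$ has at most one element.

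**Tree decompositions.** A *tree decomposition* of a directed graph $G$ is a tree $T$ whose nodes $\nu$ carry sets $B_\nu$ of vertices of $G$, called *bags*. The two ends of every edge must occur together in a bag. The nodes whose bags contain a given vertex must form a nonempty subtree. The *width* is the largest size of a bag minus one. Directions of edges play no role in this definition, and $G$ may have cycles.

**Matrix circuits.** A *matrix circuit* $C$ of dimension $k$ is an acyclic circuit whose values are $k\times k$ Boolean matrices. Input gates are labeled by matrices. Every other gate computes the entrywise disjunction or the Boolean product of two earlier gates. The *evaluation problem* is to compute a specified entry of a specified gate, given $C$ and a bound $d\ge1$ on its depth. We put
$$L=d+\lceil\log|C|\rceil+2,$$
where $|C|$ is the length of the description of $C$, with all labels written out.

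It is convenient to give all gates the same form. Pad the matrices with zeros so that $k\ge L$, and add an input gate $I$ for the identity matrix. Let $\Gamma$ be the resulting set of gates. Then $k,|\Gamma|\le2^L$. To each gate $g$ assign four *predecessors* $(g_{00},g_{01},g_{10},g_{11})$:

- $(e,f,e,f)$ if $g$ is the product of $e$ and $f$;
- $(e,I,f,I)$ if $g$ is the disjunction of $e$ and $f$;
- $(g,I,g,I)$ if $g$ is an input gate.

For a family $Y=(Y_g)_{g\in\Gamma}$ of Boolean matrices, define
$$\Phi(Y)_g=Y_{g_{00}}Y_{g_{01}}\ \vee\ Y_{g_{10}}Y_{g_{11}}.$$
The map $\Phi$ is monotone for the entrywise order. Let $X^0_g$ be the label of $g$ if $g$ is an input gate, and the zero matrix otherwise. Let $X^j=\Phi^j(X^0)$. By induction, $X^j_g$ is the value of $g$ whenever $j$ is at least the depth of $g$. The task is thus to compute an entry of $X^d$.

**Expanders.** We use the Margulis graph on $\mathbb Z_m^2$. Its edges are given by eight explicit affine permutations, closed under inversion, and its nontrivial normalized eigenvalues have absolute value at most $5\sqrt2/8$ [HLW06, Theorem 8.2].

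Taking a fixed power gives an absolute constant $\Delta$ and, for every $m$, permutations $\pi_0,\dots,\pi_{\Delta-1}$ of $\mathbb Z_m^2$ whose graph has eigenvalue bound $1/8$. These permutations and their inverses are computable in space $O(\log m)$ and time polynomial in $\log m$.

**Lemma 2.2.** *Let $Z\subseteq\mathbb Z_m^2$ have density at most $1/2$.*

1. *The set of $\sigma$ such that $\pi_i(\sigma)\in Z$ for all $i$ has density at most $1/64$.*
2. *A random walk with $R$ steps and a uniform starting point stays in $Z$ with probability at most $(5/8)^R$.*

*Proof.* Let $\zeta$ be the density of $Z$. The function $f=\mathbf 1_Z-\zeta$ has mean zero and mean square $\zeta(1-\zeta)$. Hence the function $\sigma\mapsto\Delta^{-1}\sum_i f(\pi_i(\sigma))$ has mean square at most $\zeta(1-\zeta)/64$. It equals $1-\zeta$ on the set in item 1, so that set has density at most $\zeta/(64(1-\zeta))\le1/64$.

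Item 2 is the standard bound $(\zeta+\lambda)^R$ for a graph with eigenvalue bound $\lambda$ [HLW06, Theorem 3.6]. ∎

## 3 Evaluating matrix circuits with one key per level

In this section we solve the evaluation problem in space $O(k+L^2)$. This is already the desired bound when $k\ge L^2$, and the construction is also the basis of Section 4.

### 3.1 Representing Boolean matrices over a fixed field

Let $F$ be the field with 16 elements. Let $m\ge32\Delta k$ be a power of 16, to be chosen later, and let $K$ be the extension of $F$ with $m$ elements. A defining polynomial for $K$ can be found by exhaustive search in space $O(\log m)$. Fix a nonzero $F$-linear map $\varphi:K\to F$, such as the first coordinate. Using binary encodings, we identify $\Omega=K^2$ with $\mathbb Z_m^2$ as a set, so that the permutations $\pi_i$ act on $\Omega$.

**Definition 3.1.** A family $(A(\sigma))_{\sigma\in\Omega}$ of $k\times k$ matrices over $F$ *represents* a Boolean matrix $X$ if, for all $p,q\in[k]$:

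- when $X[p,q]=0$, we have $A(\sigma)[p,q]=0$ for every $\sigma$;
- when $X[p,q]=1$, we have $A(\sigma)[p,q]\ne0$ for at least three quarters of the $\sigma$.

A *key* is an affine map $h:K^2\to K^2$, not necessarily invertible. There are $m^6$ keys. For a uniformly random key, the values $h(\sigma)$ are uniform and pairwise independent.

For $(\alpha,\beta)\in K^2$, $i\in[\Delta]$, and $b\in\{0,1\}$, let $D_{i,b}(\alpha,\beta)$ be the diagonal matrix whose entry at position $r\in[k]$ is
$$\varphi\big(\beta\,\alpha^{(2i+b)k+r}\big).$$

Given a family $Y$ of Boolean matrices and keys $h_1,h_2,\dots$, we define matrices $A^j_g(\sigma)$ over $F$. At level zero, $A^0_g(\sigma)$ is $Y_g$, read as a matrix over $F$. For $j\ge1$,
$$A^j_g(\sigma)=\sum_{i\in[\Delta]}\ \sum_{b\in\{0,1\}}A^{j-1}_{g_{b0}}(\pi_i(\sigma))\;D_{i,b}(h_j(\sigma))\;A^{j-1}_{g_{b1}}(\pi_i(\sigma)).\tag{1}$$
The sum over $i$ repairs the losses of level $j-1$, and the diagonal matrices limit new cancellations.

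**Lemma 3.2.**

1. *For every choice of keys, $A^j_g(\sigma)[p,q]\ne0$ implies $\Phi^j(Y)_g[p,q]=1$.*
2. *Fix $h_1,\dots,h_{j-1}$ such that $A^{j-1}_e$ represents $\Phi^{j-1}(Y)_e$ for each predecessor $e$ of $g$. For a uniformly random $h_j$, the probability that $A^j_g$ does not represent $\Phi^j(Y)_g$ is at most $11k^2/m^2$.*

*Proof.* Item 1 follows by induction, since a nonzero entry in (1) has a nonzero summand.

For item 2, fix $p,q$ with $\Phi^j(Y)_g[p,q]=1$. There are $b$ and $r$ such that
$$\Phi^{j-1}(Y)_{g_{b0}}[p,r]=\Phi^{j-1}(Y)_{g_{b1}}[r,q]=1.$$
Let $Z$ be the set of $\tau\in\Omega$ with $A^{j-1}_{g_{b0}}(\tau)[p,r]\cdot A^{j-1}_{g_{b1}}(\tau)[r,q]=0$. By hypothesis, its density is at most $1/2$. Call $\sigma$ *exceptional* if $\pi_i(\sigma)\in Z$ for all $i$. By Lemma 2.2, at most $m^2/64$ elements are exceptional.

Write $h_j(\sigma)=(\alpha,\beta)$. Since $\varphi$ is $F$-linear, (1) gives $A^j_g(\sigma)[p,q]=\varphi(\beta f_\sigma(\alpha))$, where
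$$f_\sigma(\xi)=\sum_{i,b',r'}A^{j-1}_{g_{b'0}}(\pi_i(\sigma))[p,r']\;A^{j-1}_{g_{b'1}}(\pi_i(\sigma))[r',q]\;\xi^{(2i+b')k+r'}.$$
This polynomial does not depend on $h_j$. Its exponents are distinct and smaller than $2\Delta k$. If $\sigma$ is not exceptional, then $f_\sigma\ne0$, and therefore
$$\Pr\big[A^j_g(\sigma)[p,q]=0\big]\le\frac{2\Delta k}{m}+\frac1{16}\le\frac18.$$

These events are pairwise independent. The number of nonexceptional $\sigma$ at which the entry vanishes thus has mean and variance at most $m^2/8$. For the entry to vanish at more than $m^2/4$ elements of $\Omega$, this number must exceed its mean by more than $7m^2/64$. By Chebyshev's inequality, this has probability at most
$$\frac{m^2/8}{(7m^2/64)^2}<\frac{11}{m^2}.$$
A union bound over $p,q$ concludes the proof. ∎

### 3.2 Applying the matrices in place

We use three registers, each holding a vector of $F^k$, and a variable $\sigma\in\Omega$. We make no assumption on the initial contents of the registers.

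A singular diagonal matrix cannot be applied to a register reversibly. We therefore write each $D_{i,b}$ as a sum $E_{i,b,0}+E_{i,b,1}$ of two invertible diagonal matrices. Fix $\theta\in F\setminus\{0,1\}$. A diagonal entry $a\ne1$ is split as $1+(a+1)$, and the entry $1$ is split as $\theta+(\theta+1)$.

In the following procedures, $x,y,z$ name the three registers in some order.

```
Procedure add(g, j, x, y, z)
  if j = 0 then
    for each p, q in [k] do
      if Y_g[p,q] = 1 then y[p] ← y[p] + x[q]
  else
    for each i in [Δ] and b, c in {0,1} do
      repeat twice
        σ ← π_i(σ);  add(g_{b1}, j−1, x, z, y);  σ ← π_i⁻¹(σ)
        z ← E_{i,b,c}(h_j(σ)) · z
        σ ← π_i(σ);  add(g_{b0}, j−1, z, y, x);  σ ← π_i⁻¹(σ)
        z ← E_{i,b,c}(h_j(σ))⁻¹ · z

Procedure entry(g, j, p, q)
  a ← y[p]
  add(g, j, x, y, z);  x[q] ← x[q] + 1;  add(g, j, x, y, z)
  a ← a + y[p]
  add(g, j, x, y, z);  x[q] ← x[q] + 1;  add(g, j, x, y, z)
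  return a
```

**Lemma 3.3.** *The call $\mathtt{add}(g,j,x,y,z)$ adds $A^j_g(\sigma)x$ to $y$ and leaves $x,z,\sigma$ unchanged. The call $\mathtt{entry}(g,j,p,q)$ returns $A^j_g(\sigma)[p,q]$, leaves all registers and $\sigma$ unchanged, and makes $4k^2(16\Delta)^j$ queries to entries of $Y$.*

*Proof.* We argue by induction on $j$, the case $j=0$ being clear. Fix $i,b,c$, and put
$$U=A^{j-1}_{g_{b0}}(\pi_i(\sigma)),\qquad V=A^{j-1}_{g_{b1}}(\pi_i(\sigma)),\qquad E=E_{i,b,c}(h_j(\sigma)).$$
Let $z_0$ be the content of $z$ before the two repetitions. The first repetition leaves $z_0+Vx$ in $z$ and adds $UE(z_0+Vx)$ to $y$. As $F$ has characteristic two, the second restores $z_0$ and adds $UEz_0$ to $y$. Together they add $UEVx$. Summing over $i,b,c$ gives (1).

Let $A=A^j_g(\sigma)$, and let $e_q$ be the $q$-th unit vector. The first two calls in `entry` add $Ax+A(x+e_q)=Ae_q$ to $y$, so the returned value is $A[p,q]$. The next line of calls restores $x$ and $y$. Finally, each call of `add` at a positive level makes $16\Delta$ recursive calls, which gives the number of queries. ∎

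**Remark 3.4 (Size of the stack).** A pending call of `add` at a positive level needs only $O(1)$ bits. It stores $i,b,c$, its position in the loop body, and the roles of the registers. It stores no copy of $\sigma$, since $\sigma$ is updated reversibly. Nor does it store a gate or a level: these are recomputed from the outermost call by following the choices recorded on the stack. Diagonal matrices are applied entry by entry. The scratch space for these operations is released before every recursive call and every query to $Y$.

**Theorem 3.5.** *The evaluation problem can be solved in time $2^{O(L)}$ and space $O(k+L^2)$.*

*Proof.* Take $Y=X^0$, and let $m$ be the least power of 16 with $m\ge32\Delta k2^L$. Then $\log m=O(L)$ and $11k^2|\Gamma|<m^2$.

We choose and store $h_1,\dots,h_d$ in this order, so that $A^j_g$ represents $X^j_g$ for all $g$. This holds for $j=0$. If it holds for $j-1$, then Lemma 3.2 and a union bound over $\Gamma$ show that a suitable $h_j$ exists.

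To find it, we try all $m^6$ keys. An entry of $X^{j-1}$ is 1 exactly when the corresponding entry of $A^{j-1}(\sigma)$ is nonzero for some $\sigma$, which we test with `entry`. We can hence compute every entry of $X^j=\Phi(X^{j-1})$, and check Definition 3.1 for a candidate key by counting. Once $h_d$ is found, we read off the required entry of $X^d$ in the same way.

There are $2^{O(L)}$ calls of `entry`, each taking time $2^{O(L)}$. The registers occupy $12k$ bits and the keys $O(L^2)$ bits. By Remark 3.4, everything else occupies $O(L)$ bits. ∎

## 4 Reusing the keys

It remains to treat the case $L\le k\le L^2$, where storing the keys is the main cost. We cannot simply use one key at all levels, because Lemma 3.2 requires $h_j$ to be independent of the matrices at level $j-1$.

Instead, we return to Boolean matrices after every $\lceil\log k\rceil$ levels. When this rounding succeeds, its result is the true Boolean value, which does not depend on the keys. The same keys can then be used again. Each rounding costs $O(\log k)$ bits on the stack, that is, $O(1)$ bits per level.

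### 4.1 Stages and schedules

Put $u=\lceil\log k\rceil$, and let $m$ now be the least power of 16 with $m\ge32\Delta k^2$. Let
$$a_s=\min(su,d)\qquad\text{for }0\le s\le S=\lceil d/u\rceil.$$
For $s\ge1$, *stage $s$* consists of the $j_s=a_s-a_{s-1}\le u$ levels following $a_{s-1}$.

A *schedule* is a tuple $\eta=(h_1,\dots,h_u)$ of keys. We write $A^j_g[Y,\eta]$ for the family defined by (1) from $Y$ and $\eta$. The schedule is *bad for $(s,g)$* if $A^{j_s}_g[X^{a_{s-1}},\eta]$ does not represent $X^{a_s}_g$. This notion refers only to the true matrices $X^j$.

**Lemma 4.1.** *For each pair $(s,g)$, at most half of the schedules are bad.*

*Proof.* Start from $g$ at level $j_s$ and repeatedly take predecessors. At positive levels we meet at most $\sum_{i<u}4^i\le4k^2/3$ pairs of a gate and a level. If the schedule is bad, then representation fails for one of these pairs while holding for its four predecessors. By Lemma 3.2, the probability of this is at most $(4k^2/3)\cdot11k^2/m^2\le1/2$. ∎

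There are $(m^{3u})^2$ schedules, so we may identify them with the vertices of the expander on $\mathbb Z_{m^{3u}}^2$. A *plan* is a walk $\eta_0,\dots,\eta_R$ in this graph with $R=3L$ steps. It is described by its starting point and its steps. Since $k\le L^2$, this takes
$$O(u\log m+R)=O(\log^2k+L)=O(L)$$
bits.

A plan determines Boolean families $Y^0,\dots,Y^S$. We put $Y^0=X^0$ and
$$Y^s_g[p,q]=1\iff A^{j_s}_g[Y^{s-1},\eta_\rho](\sigma)[p,q]\ne0\ \text{ for some }\rho\le R\text{ and }\sigma\in\Omega.\tag{2}$$

**Lemma 4.2.** *Every plan satisfies $Y^S\le X^d$ entrywise, and some plan satisfies $Y^S=X^d$.*

*Proof.* By Lemma 3.2(1), we have $Y^s\le\Phi^{j_s}(Y^{s-1})$. Since $\Phi$ is monotone, induction gives $Y^s\le X^{a_s}$ for every $s$.

By Lemmas 2.2 and 4.1, the probability that all schedules of a random plan are bad for a given pair $(s,g)$ is at most $(5/8)^{3L}<4^{-L}$. There are at most $L2^L\le4^L$ pairs. Hence some plan contains, for every pair, a schedule that is not bad for it.

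Fix such a plan and assume $Y^{s-1}=X^{a_{s-1}}$. For each $g$, one of the families in (2) represents $X^{a_s}_g$. Thus $Y^s\ge X^{a_s}$, and equality follows. Induction on $s$ gives $Y^S=X^d$. ∎

### 4.2 The algorithm

For a fixed plan, the following procedure computes $Y^s_g[p,q]$. Each pending call has its own variables $\rho$ and $\sigma$, but all calls share the same three registers.

```
Procedure bit(s, g, p, q)
  if s = 0 then return X⁰_g[p,q]
  for each ρ in {0,…,R} and σ in Ω do
    run entry(g, j_s, p, q) with the keys η_ρ,
      answering each query Y_e[p',q'] by bit(s−1, e, p', q')
    if the result is nonzero then return 1
  return 0
```

**Theorem 4.3.** *The evaluation problem can be solved in time $2^{O(L)}$ and space $O(k+L)$.*

*Proof.* If $k>L^2$, apply Theorem 3.5. Otherwise, enumerate all plans, and answer 1 exactly when $\mathtt{bit}(S,g,p,q)$ returns 1 for one of them.

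*Correctness.* We show by induction on $s$ that `bit` returns $Y^s_g[p,q]$ and restores the three registers, whatever they contain. This is clear for $s=0$. For $s>0$, the induction hypothesis says that the inner calls answer queries to $Y^{s-1}$ with no side effects. The claim then follows from Lemma 3.3 and (2). By Lemma 4.2, the final answer is correct.

*Space.* The registers occupy $12k$ bits and the plan occupies $O(L)$ bits. A pending stage stores:

- the variables $\rho$ and $\sigma$;
- a constant number of elements of $[k]$ and of $F$;
- at most $u+1$ frames of `add`, each otherwise of constant size.

As $R\le3k$ and $m=O(k^2)$, this is $O(u)$ bits. All stages together therefore use $O(Su)=O(d+u)=O(L)$ bits.

As in Remark 3.4, the current gate, level, and stage are recomputed from the whole stack. A key is recomputed when needed, by following the plan for $\rho$ steps. One scratch area of $O(L)$ bits serves all these operations.

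*Time.* One call of `bit` makes at most
$$(R+1)\,m^2\cdot4k^2(16\Delta)^u=2^{O(u)}$$
calls at the preceding stage. The total number of calls for one plan is thus $2^{O(Su)}=2^{O(L)}$. Each call performs $2^{O(L)}$ steps of its own, and there are $2^{O(L)}$ plans. ∎

## 5 From matrices to graphs and automata

### 5.1 Reachability along a tree decomposition

We first express reachability by a matrix circuit of logarithmic depth. The balancing of the tree is standard (compare [EJT10]). Computing a transitive closure at every node of the balanced tree would multiply the depth by $\log w$. We avoid this factor by shrinking the tree and the path within a single recursion.

**Lemma 5.1.** *Let a directed graph $G$, vertices $s,t$, and a tree decomposition of width $w$ be given by an input of length $N$. In space $O(\log N)$ one can construct a matrix circuit of dimension $6(w+3)$ and depth $O(\log N)$, with an entry that is 1 exactly when $t$ is reachable from $s$.*

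*Proof.* Add $s$ and $t$ to all bags. Replace each node of the tree $T$ of degree greater than three by a path of nodes with the same bag, so that $T$ has maximum degree three.

*Pieces.* We recursively split $T$ into subtrees, called *pieces*. A *boundary edge* of a piece is an edge of $T$ with exactly one end in it. We maintain that there are at most four. A piece $P$ with at least two nodes is split into pieces $P_0,P_1$ by deleting an edge $\nu_0\nu_1$, with $\nu_i\in P_i$, chosen as follows.

- If $P$ has at most three boundary edges, take the first edge that leaves at most $3|P|/4$ nodes on each side. The edge from a centroid to its largest branch has this property.
- If $P$ has four boundary edges, take the first edge that leaves two of them on each side. The subtree of $T$ connecting their four outer ends has two branching nodes, both in $P$, and any edge between these nodes has this property.

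In the second case, both parts have three boundary edges. Of two consecutive splits, at least one is therefore of the first kind, and the recursion has depth $O(\log N)$.

Let $V(P)$ be the union of the bags of $P$, and let $G[P]$ be the subgraph it induces. If $P$ is a single node, its *interface* $W(P)$ is its bag. Otherwise, $W(P)$ is the union of $B_{\nu_0}$, $B_{\nu_1}$, and the bags at the inner ends of the boundary edges. Thus $|W(P)|\le6(w+3)$ and $s,t\in W(P)$. The following properties hold when $P$ is split.

1. $V(P_0)\cap V(P_1)\subseteq B_{\nu_0}\cap B_{\nu_1}$, since the bags containing a vertex form a subtree.
2. Every edge of $G[P]$ belongs to $G[P_0]$ or $G[P_1]$. Indeed, a vertex of $V(P_0)\setminus V(P_1)$ and a vertex of $V(P_1)\setminus V(P_0)$ occur only on opposite sides of $\nu_0\nu_1$ in $T$, so they share no bag.
3. $W(P)\cap V(P_i)\subseteq W(P_i)$. Indeed, a bag contributing to $W(P)$ whose node lies in $P_i$ also contributes to $W(P_i)$. Vertices coming from the other bags are covered by property 1.

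*The recursion.* We define relations $\mathcal R(P,j)$ on $W(P)$. Let $\mathcal R(P,0)$ be the identity $\mathrm{Id}$. For $j\ge1$, let
$$\mathcal R(P,j)=\mathcal R(P,j-1)\;\big(\mathrm{Id}\cup\mathcal S(P,j)\big)\;\mathcal R(P,j-1),\tag{3}$$
where juxtaposition denotes composition. Here $\mathcal S(P,j)$ is the edge relation of $G[P]$ if $P$ is a single node. Otherwise,
$$\mathcal S(P,j)=\big(\mathcal R(P_0,j)\cup\mathcal R(P_1,j)\big)\cap W(P)^2.$$
By induction, every pair in $\mathcal R(P,j)$ is joined by a walk in $G$.

Conversely, we claim that $\mathcal R(P,j)$ contains every pair of $W(P)^2$ joined by a walk in $G[P]$ with $\lambda<2^j$ edges. We use induction on $j$ and on $|P|$. The case $\lambda=0$ is clear.

For $\lambda>0$, cut the walk into segments. If $P$ is a single node, the segments are the individual edges. Otherwise, use property 2 to assign each edge to $G[P_0]$ or $G[P_1]$, and take maximal runs with the same assignment. By properties 1 and 3, the ends of a run in $G[P_i]$ lie in $W(P)\cap W(P_i)$. In both cases, using the induction hypothesis for $P_i$, the ends of every segment form a pair of $\mathcal S(P,j)$.

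Consider the segment containing edge number $\lceil\lambda/2\rceil$. The parts of the walk before and after it each have fewer than $2^{j-1}$ edges, and their ends lie in $W(P)$. By induction they give pairs of $\mathcal R(P,j-1)$, and (3) proves the claim.

It follows that $t$ is reachable from $s$ exactly when $(s,t)\in\mathcal R(T,\lceil\log N\rceil)$.

*The circuit.* Number each interface in increasing order of vertex names, and view the relations as Boolean matrices padded with zeros. Let $J_i$ be the matrix matching each vertex of $W(P)\cap W(P_i)$ with itself under the two numberings. For a split piece,
$$\mathcal S(P,j)=J_0\,\mathcal R(P_0,j)\,J_0^{\mathsf T}\ \vee\ J_1\,\mathcal R(P_1,j)\,J_1^{\mathsf T}.$$
Hence $\mathcal R(P,j)$ is obtained by a constant number of gates from explicit matrices and from $\mathcal R(P,j-1)$, $\mathcal R(P_0,j)$, and $\mathcal R(P_1,j)$. Each dependency either decreases $j$ or descends to a smaller piece. The circuit therefore has depth $O(\log N)$ and polynomial size.

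Finally, name each piece by the $O(\log N)$ binary choices leading to it. From this name, its boundary edges can be computed in logarithmic space by redoing the splits, keeping only the boundary edges of the current piece. This requires only connectivity tests and counting in a forest. The interfaces, their numberings, and all gates can then be produced in logarithmic space. ∎

Our main theorem follows.

**Theorem 5.2.** *Given a directed graph and a tree decomposition of width $w$, of total size $N$, reachability can be decided deterministically in time $N^{O(1)}$ and space $O(w+\log N)$. The constants do not depend on $w$. In particular, the problem is in $\mathsf L$ for $w=O(\log N)$.*

*Proof.* Apply Theorem 4.3 to the circuit of Lemma 5.1, for which $L=O(\log N)$. Each bit of its description is recomputed when needed, in polynomial time and $O(\log N)$ additional space. ∎

Numbering the vertices so that adjacent ones differ by at most $w$ yields a decomposition whose bags are the intervals of $w+1$ vertices. This gives the last row of Table 1. For larger widths, time can be traded for space.

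**Corollary 5.3.** *The same problem can be decided in space $O\big(\log N\cdot\log(2+w/\log N)\big)$.*

*Proof.* Let $k=6(w+3)$ and $\kappa=\lceil k/\log N\rceil$. Cut every matrix of the circuit into $\kappa^2$ blocks of dimension $\lceil k/\kappa\rceil=O(\log N)$, padding with zeros. A block of a product is a disjunction of $\kappa$ products of blocks, which we compute by a balanced tree of gates. The new circuit has polynomial size, dimension $O(\log N)$, and depth $O(\log N\cdot\log(2\kappa))$. It is constructible in logarithmic space, and Theorem 4.3 applies. ∎

### 5.2 Determinizing 2NFAs

**Theorem 5.4.** *Let $\mathcal A$ be an $n$-state 2NFA over any finite alphabet, and let $\ell\ge2$. There is a halting 2DFA with $2^{O(n)}\ell^{O(1)}$ states that agrees with $\mathcal A$ on all words of length at most $\ell$. There is also one with*
$$2^{O(\Lambda\log(2+n/\Lambda))}\ \text{ states},\qquad\text{where }\Lambda=\log(n\ell).$$
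*All constants are absolute. In particular, $2^{o(n)}$ states suffice when $\ell=2^{o(n)}$.*

*Proof.* The configuration graph of $\mathcal A$ on a word $v$ has a path decomposition of width $2n-1$, with bags $Q\times\{i,i+1\}$. Encode the graph by its adjacency matrix, followed by this decomposition and the initial and accepting configurations. For $|v|\le\ell$ the encoding has length $(n\ell)^{O(1)}$. Each of its bits is determined by its address, by $|v|$, and by at most one tape symbol, whose position is determined by the address and $|v|$.

The 2DFA first counts the length of its input, and halts if the length exceeds $\ell$. Otherwise it simulates the algorithm of Theorem 5.2 on the encoding. Its state records $|v|$, the position of its own head, and the configuration of the algorithm. To supply an input bit, it moves to the relevant cell. The dependence of that bit on the scanned symbol is built into the transition function, so the alphabet does not affect the number of states.

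A state has $O(n+\log\ell)$ bits, which gives the first bound. Using Corollary 5.3 in place of Theorem 5.2 gives the second. ∎

**Corollary 5.5.** *Every $n$-state 2NFA recognizing a finite or cofinite language has an equivalent halting 2DFA with $2^{O(n)}$ states.*

*Proof.* The language of an $n$-state 2NFA is recognized by a one-way nondeterministic automaton with $2^{O(n)}$ states [Kap05], and so is its complement [Var89]. Whichever of the two is finite therefore contains only words shorter than some $\ell=2^{O(n)}$. Apply Theorem 5.4, rejecting longer words in the finite case and accepting them in the cofinite case. ∎

## 6 Conclusion

A two-way nondeterministic computation across a cut is described by quadratically many bits. We have shown that a deterministic simulation needs only linearly many, plus the logarithm of the input length. The same holds for directed reachability along any given tree decomposition.

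A substantially better dependence on the width would be a major advance. Polynomial time with space $O(w^{1-\varepsilon}+\log N)$, applied to the decomposition with a single bag, would improve the general time–space bound of Barnes, Buss, Ruzzo, and Schieber [BBRS98].

Three questions are left open here. The first is whether the factor $\ell^{O(1)}$ in Theorem 5.4 can be removed. Together with [Ope26], this would show that determinizing 2NFAs costs $2^{\Theta(n)}$ states. The second is whether $2^{\Omega(n)}$ states are already necessary on inputs of length $2^{O(n)}$, since the lower bound of [Ope26] places no limit on the length. The third is whether logarithmic space suffices for every polylogarithmic width, which would give $\mathsf{NSPACE}(\log\log N)\subseteq\mathsf L$.
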